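\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{df-no-num}{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\spg}{\mathfrak{sp}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}

\begin{document}
\title[Hyperelliptic curves with level structure]{Brauer groups and stable cohomology of moduli of hyperelliptic curves with level structure}
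\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Brauer group of the space of complex hyperelliptic curves $y^2=f(x)$, with $f$ monic of large odd degree, equipped with a level $p$ structure, for every prime $p\geq 19$. More generally, we compute the mod $p$ cohomology of this space in all degrees up to $(p-3)/8$.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Brauer groups and level structures}
Di Lorenzo and Pirisi \cite{DP} computed the Brauer group of the stack $\Hcal_g$ of hyperelliptic curves. In every genus it contains a class of order two pulled back from ${\rm BS}_{2g+2}$, that is, from the monodromy of level $2$. Their method rests on a presentation of $\Hcal_g$ as a quotient of an open subset of a representation. No such presentation is available once we add a level structure of odd order.

Let $\Ucal_g$ be the variety of monic square-free complex polynomials $f$ of degree $2g+1$. For an odd prime $p$, let $\Ucal_g[p]\to\Ucal_g$ be the cover parametrizing symplectic bases of the $p$-torsion of the Jacobian of $y^2=f(x)$. It is a classifying space for the level $p$ congruence subgroup $K_g$ of the braid group on $2g+1$ strands.

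The stability theorems of Putman \cite{Put} for level covers of $\mathcal M_g$ and of Landesman and Levy \cite{LL} for Hurwitz spaces compute the rational cohomology of covers of this kind. A Brauer group is a matter of torsion, and here most of it is at the prime of the level. For congruence subgroups of ${\rm SL}_n(\ZZ)$ the cohomology at that prime was studied by Calegari \cite{Cal} and Randal-Williams \cite{RWcong}. We determine it for $K_g$.

\subsection*{Main results}
We have two aims:
\begin{enumerate}
\item \emph{computing the full Brauer group of} $\Ucal_g[p]$, or equivalently the Schur multiplier of $K_g$;
\item \emph{computing the mod $p$ cohomology of} $\Ucal_g[p]$ in a range of degrees that grows linearly with $p$.
\end{enumerate}
Both answers involve the following numbers.

\begin{df-no-num}
For a $\bQ$-vector space $W$, let $\Lie(W)$ be the graded Lie algebra generated by $\Lambda^2W\oplus\bQ$ in degree $1$, with relations $\Lambda^4W\subset S^2\Lambda^2W$ in degree $2$. Let $\mathcal S^\bullet(W)$ be the free graded-commutative algebra on the spaces $\Lie_{j+1}(W)$, $j\geq 1$, placed in degree $j$. Let $m_{b,\lambda}$ be the multiplicity of the Schur functor $S_\lambda$ in $\mathcal S^b$, and set
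\[\rho_b=\sum_\lambda m_{b,\lambda}\,d_\lambda,\]
where $d_\lambda$ is the dimension of the irreducible representation of $\Sp_{2g}(\mathbb C)$ of highest weight $\lambda$.
\end{df-no-num}

The first two values are
\begin{align*}
\rho_1&=d_{22}+d_{11}+1=g^2(4g^2-1)/3,\\
\rho_2&=d_{431}+d_{3221}+d_{33}+2d_{321}+d_{2211}+2d_{22}+2d_{211}+2d_{11}.
\end{align*}

\begin{maintheorem}\label{main:Br}
Let $p\geq 19$ be a prime, and let $g$ be sufficiently large in terms of $p$. Set $s=g(2g+1)$ and $r_g=\binom{s-1}{2}+(s-1)\rho_1+\rho_2+1$. Then
\[\Br(\Ucal_g[p])\simeq H_2(K_g,\ZZ)\simeq \ZZ/2\ZZ\oplus\ZZ/(p^2-1)\ZZ\oplus(\ZZ/p\ZZ)^{\oplus r_g}.\]
\end{maintheorem}

The first summand is the class of Di Lorenzo and Pirisi. The second comes from the third homology of the finite symplectic group. The rank $r_g$ is a polynomial in $g$, independent of $p$, with leading term $\frac89g^8$.

This is deduced from the case $k=2$ of the next result.

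\begin{maintheorem}\label{main:coh}
Let $k\geq1$, let $p\geq 8k+3$ be a prime, and let $g$ be sufficiently large in terms of $p$ and $k$. There are invariant classes $\theta_i$ of degree $4i-2$ and subrepresentations $R^b\subset H^b(\Ucal_g[p],\FF_p)$ of $\Sp_{2g}(\FF_p)$ such that the cup product
\[\Lambda^\bullet\big(\spg_{2g}(\FF_p)^\vee\big)\otimes\FF_p[\theta_1,\theta_2,\dots]\otimes R^\bullet\longrightarrow H^\bullet(\Ucal_g[p],\FF_p)\]
is an isomorphism in degrees $\leq k$. The dual of $R^b$ has a filtration in which the module of traceless tensors of type $\lambda$ appears $m_{b,\lambda}$ times. In particular $\dim R^b=\rho_b$.
\end{maintheorem}

Group completion describes hyperelliptic curves with a \emph{bounded} number of $p$-torsion points, whereas a level structure consists of $2g$ of them. The link is Theorem \ref{thm:detect}: by a duality property of simple modules of $\Sp_{2g}(\FF_p)$, boundedly many points in general position detect every finitely generated family of representations, even in characteristic $p$.

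We use several ideas from earlier work. Symplectic modules and their use for congruence subgroups are due to Putman and Sam \cite{PS}. The stable twisted homology of $\Sp_{2g}(\FF_p)$ is due to Djament and Vespa \cite{DV}. Our tensor modules imitate the characteristic zero theory of Sam and Snowden \cite{SS}, and the calculus of diagrams follows Kupers and Randal-Williams \cite{KRW}. The space $A$ of Section \ref{sec:marked} was proposed by Ellenberg, Venkatesh and Westerland \cite{EVW}. Its rational analogue, and with it the numbers $m_{b,\lambda}$, appears in the work of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} on braid groups with symplectic coefficients.

Our results have the following limits. The bound on $g$ comes from a noetherianity theorem and is not effective. We work over $\mathbb C$, and we do not treat small primes. Our curves have a marked Weierstrass point, and we do not treat the level covers of $\Hcal_g$ itself.

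\subsection*{Outline of the paper}
Section \ref{sec:prelim} contains the representation theory, including the detection theorem. In Section \ref{sec:fg} we show that the homology groups of the $K_g$ form finitely generated symplectic modules. Section \ref{sec:marked} computes the stable cohomology of hyperelliptic curves with boundedly many torsion points. We combine these results in Section \ref{sec:coh} to prove Main Theorem \ref{main:coh}. In Section \ref{sec:Br} we pass to integral coefficients and obtain the Brauer group.

\subsection*{Notation}
Throughout, $p$ is an odd prime and $\FF=\FF_p$. Homology has coefficients in $\FF$ unless stated otherwise. We write $H_0\subset H_1\subset\cdots$ for the standard symplectic $\FF$-vector spaces, with $\dim H_g=2g$, and $G_g=\Sp(H_g)$. The index $\infty$ denotes a colimit over $g$. We write $V[j]$ for $V$ placed in degree $j$, and $\Sym$ for the free graded-commutative algebra. Schur functors of graded spaces are formed with the Koszul sign rule.

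\section{Preliminaries}\label{sec:prelim}

\subsection{Symplectic modules and markings}
A \emph{symplectic module} $M$ is a functor from finite-dimensional symplectic $\FF$-spaces and isometric embeddings to modules over a ring, which will be $\FF$ or a localization of $\ZZ$. Equivalently, it is a sequence of $G_g$-modules $M_g$ with equivariant maps $M_g\to M_{g+1}$, such that $\Sp(H_g^\perp\cap H_{g'})$ fixes the image of $M_g$ in $M_{g'}$ for all $g'>g$.

\begin{thm}[Putman, Sam \cite{PS}]\label{thm:PS}
A submodule of a finitely generated symplectic module is finitely generated.
\end{thm}

A finitely generated module vanishes for large $g$ if and only if $M_\infty=0$. We call such a module \emph{eventually zero}, and we work modulo these modules. We will also use that $H_i(G_g,\ZZ)$ stabilizes, that $H_i(G_\infty,\ZZ)$ is finite of order prime to $p$ for $i>0$, and that
\begin{equation}\label{eq:Sp}
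H_1(G_\infty,\ZZ)=H_2(G_\infty,\ZZ)=0,\qquad H_3(G_\infty,\ZZ)=\ZZ/(p^2-1)\ZZ.
\end{equation}
See \cite{FP}.

Let $W$ be a finite-dimensional $\FF$-vector space. A \emph{marking} of a symplectic space $V$ is a linear map $\mu:V\to W$. Define
\[\Phi M(W)=\operatorname{colim}_{(V,\mu)}M(V),\]
where the colimit is over marked spaces and embeddings that respect the markings. Thus $\Phi$ is left adjoint to the restriction from functors on vector spaces to symplectic modules.

A marking $\mu$ of $H_\infty$ is \emph{generic} if it is surjective on $H_g^\perp$ for every $g$. We denote its stabilizer by $G(W)\subset G_\infty$.

\begin{lm}\label{lm:Witt}
\begin{enumerate}
\item A marked space $(V',\nu)$ embeds in any $(V,\mu)$ such that $\mu$ is surjective and $\dim V$ is large in terms of $\dim V'$ and $\dim W$.
\item For a generic marking, $\Phi M(W)=(M_\infty)_{G(W)}$.
\item If moreover $\dim W$ is even, then $G(W)$ is the stable symplectic group of $\ker\mu$, and $G(W)\to G_\infty$ is an integral homology isomorphism.
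\end{enumerate}
\end{lm}
\begin{proof}
(1) Choose a linear lift $f:V'\to V$ of $\nu$. Choose a symplectic subspace $V''\subset\ker\mu\cap f(V')^\perp$ of dimension $2\dim V'$. Every alternating form on $V'$ is pulled back along some $f':V'\to V''$, so we can make $f+f'$ isometric.

(2) Both sides are right exact, so we may take $M$ to be free on the embeddings of a space $V$. We must then show that the $G(W)$-orbits of embeddings $V\to H_\infty$ correspond to markings of $V$. Every marking occurs, by (1). Suppose two embeddings induce the same marking. For large $g$ their images meet the subspace $W^\vee\subset H_g^\vee=H_g$ trivially. By Witt's theorem they are conjugate under an element fixing $W^\vee$ pointwise.

(3) By (1), any finite-dimensional subspace lies in a symplectic subspace $V$ such that $W^\vee\subset V$ is nondegenerate. The stabilizer of $\mu|_V$ is then $\Sp(V\cap\ker\mu)$. Now pass to the colimit.
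\end{proof}

\subsection{The detection theorem}

\begin{thm}\label{thm:detect}
Let $M$ be a finitely generated symplectic module. If $\Phi M=0$, then $M$ is eventually zero.
\end{thm}
\begin{proof}
Choose $V=H_h$ such that $M(V)$ generates $M_g$ for all $g\geq h$. Suppose that $M_g\neq0$ for some very large $g$, and let $S$ be a simple quotient of this $G_g$-module. Some $v\in M(V)$ has nonzero image in $S$, and this image is fixed by $\Sp(V^\perp)$.

Every element of $G_g$ is conjugate to its inverse by a similitude of multiplier $-1$ \cite{Won}. Comparing (Brauer) characters, $S^\vee$ is the twist of $S$ by such a similitude, which we may choose to preserve $V$. So $S$ has a nonzero linear form $f$ fixed by $\Sp(V^\perp)$. As $S$ is simple, $f(x_*v)\neq0$ for some embedding $x:V\to H_g$.

We now move $x$ into general position. Suppose that $f$ is a linear form fixed by $\Sp(Y^\perp)$ for a symplectic subspace $Y$, and that $\varphi(x)=f(x_*v)$ is not identically zero. Write $x':V\to Y^\perp$ for the projection of $x$. Let $x_0$ maximize $r=\operatorname{rk}x_0'$ among embeddings with $\varphi(x_0)\ne0$. We claim that if $r<\dim V$, then we can increase $r$ by changing $f$ and increasing $\dim Y$ by at most $2\dim V$.

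Since $x_0(\ker x_0')$ is a nonzero subspace of $Y$, there is $u\in Y$ such that $\ell=\langle x_0(-),u\rangle$ is nonzero on $\ker x_0'$. For $z\in Y^\perp$ consider the symplectic transformation
\[E_z(y)=y+\langle y,u\rangle z+\langle y,z\rangle u.\]
Pick $z_0\in Y^\perp$ outside the image of $x_0'$, and put $x=E_{-z_0}x_0$. Then $x'=x_0'-\ell\otimes z_0$ has image $J=\operatorname{im}x_0'\oplus\FF z_0$. We have $(E_zx)'=x'+\ell\otimes z$, which has rank at least $r+1$ if $z\notin J$. Hence $\varphi(E_zx)=0$ for $z\notin J$.

By Witt's theorem there is an orthogonal decomposition $Y^\perp=Y_1\oplus Y_2$, with $\dim Y_1=2(r+1)$, such that $J$ projects injectively to both summands. The form
\[f_1=\sum_{z\in z_0+Y_2}f\circ E_z\]
is fixed by $\Sp(Y_2)$. Since $J\cap(z_0+Y_2)=\{z_0\}$, we get $f_1(x_*v)=\varphi(x_0)\neq0$. The projection of $x$ to $Y_2$ has rank $r+1$, which proves the claim.

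Starting from $Y=V$, after at most $2h$ steps we have $x(V)\cap Y=0$, with $\dim Y$ bounded in terms of $h$. Let $\mu:H_g\to Y$ be the orthogonal projection. It is surjective on $x(V)^\perp$, and $x_*v$ is nonzero in the coinvariants of $M_g$ under the stabilizer of $\mu$.

On the other hand $\Phi M(Y)=0$. By Lemma \ref{lm:Witt}(2), for each marking $\nu$ of $V$ there is a marked space $(V',\nu')$ such that $M(V)$ maps to zero in the coinvariants of $M(V\oplus V')$ under the stabilizer of $\nu\oplus\nu'$. There are finitely many possibilities for $\dim Y$ and $\nu$, so $\dim V'$ is bounded independently of $g$. By Lemma \ref{lm:Witt}(1), $(V',\nu')$ embeds in $x(V)^\perp$. This is a contradiction.
\end{proof}

Since $\Phi M(W)$ is a retract of $\Phi M(W\oplus\FF)$, it suffices to consider even-dimensional $W$. We do so from now on.

\subsection{Tensor modules}
Let $T^m(V)=V^{\otimes m}$. In the category of functors on $\FF$-vector spaces, $\Ext^\bullet(T^1,T^1)$ is a divided power algebra on a class $e$ of degree $2$ \cite{FLS}. So it has a basis $e_j$ of degree $2j$, $j\geq0$, and we can take $e_j=e^j$ for $j<p$. We normalize $e$ to be the class of the linear extension given by free $\ZZ/p^2\ZZ$-modules \cite{JP}. Its restriction to $G_g$ is then the class in $H^2(G_g,\spg_{2g})$ of the extension $\Sp_{2g}(\ZZ/p^2\ZZ)$.

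A \emph{diagram} on $m$ points is a partial matching, with an element $e_j$ on each edge and a label in $W^\vee$ on each unmatched point. Diagrams are multilinear in the labels. An edge carrying $e_0=1$ is called \emph{bare}. A diagram defines a class in $H^\bullet(G(W),(T^m_\infty)^\vee)$: take the cup product of the classes $\langle -,e_j-\rangle$ for the edges and the forms $w\circ\mu$ for the labels $w$.

\begin{lm}\label{lm:diagrams}
This identifies $H^\bullet(G(W),(T^m_\infty)^\vee)$ with the space of diagrams on $m$ points.
\end{lm}
\begin{proof}
First let $W=0$. By \cite[Thm.~1]{DV}, for a polynomial functor $P$ the group $H^\bullet(G_\infty,P_\infty^\vee)$ is the cohomology with coefficients in $P^\vee$ of the category of vector spaces with an arbitrary alternating form. This is $\Ext^\bullet(P,\mathcal O)$, where $\mathcal O(V)$ is the algebra of functions on the set of alternating forms on $V$. The isomorphism is induced by restriction, so it respects products.

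By the sum-diagonal adjunction, $\Ext^\bullet(T^m,\mathcal O)$ is the $\Ext$ of functors in $m$ variables from $V_1\otimes\dots\otimes V_m$ to
\[\bigotimes_i\mathcal O(V_i)\otimes\bigotimes_{i<j}\mathcal O(V_i,V_j),\]
where $\mathcal O(V_i,V_j)$ denotes functions on bilinear forms. Split each factor into the constants and the functions vanishing at zero. By Pirashvili's vanishing lemma (see \cite{FLS}), only those summands contribute in which each variable occurs in exactly one non-constant factor. The non-constant part of $\mathcal O(V_i)$ does not contribute, as $-1$ acts on it trivially. We are left with one summand for each perfect matching.

The functor $\mathcal O(-,V_2)$ is injective, and $\Hom(T^1,\mathcal O(-,V_2))=V_2$. So each edge contributes a free $\Ext^\bullet(T^1,T^1)$-module generated by the form. The K\"unneth formula gives the result for $W=0$.

In general, filter $T^m_\infty$ using $0\to\ker\mu\to H_\infty\to W\to0$. By Lemma \ref{lm:Witt}(3) and the first case, the graded pieces have only even cohomology, and the diagrams give bases for it.
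\end{proof}

Fix $d<p-1$. Polynomial functors of degree $\leq d$ are direct sums of Schur functors $S_\lambda$, and these are simple \cite{Kuhn}. A \emph{tensor module} of degree $\leq d$ is a symplectic module over $\FF$ that is eventually a subquotient of a finite sum of modules $T^m$ with $m\leq d$. Let $V_\lambda\subset S_\lambda$ be the submodule of traceless tensors. Let $D_{m,n}$ be the space of diagrams on $m+n$ points in which no bare edge joins two of the first $m$ points.

\begin{prop}\label{prop:tensor}
\begin{enumerate}
\item For a tensor module $P$ and any $n\geq 0$, pullback gives an isomorphism
\begin{equation}\label{eq:formula}
\bigoplus_{m\leq d}\Hom(P,T^m)\otimes_{{\rm S}_m}D_{m,n}\xrightarrow{\ \sim\ }H^\bullet\big(G(W),(P\otimes T^n)_\infty^\vee\big).
\end{equation}
In particular $H_i(G(W),P_\infty)=0$ for odd $i$, and the functors $\Phi$ and $\Hom(-,T^m)$ are exact on tensor modules.
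\item Tensor modules have finite length. The simple ones are the $V_\lambda$. We have $\Phi V_\lambda=S_\lambda$, and $\dim V_\lambda(H_g)=d_\lambda$ for large $g$.
\item A finitely generated module $M$ over $\FF$ with $\dim\Phi M(W)=O((\dim W)^d)$ is a tensor module of degree $\leq d$.
\end{enumerate}
\end{prop}
\begin{proof}
By adjunction $\Hom(P,T^m)=\Hom(\Phi P,T^m)$. So Lemma \ref{lm:diagrams} shows that the maps between the $T^m$ are generated by permutations and contractions, and that \eqref{eq:formula} holds for sums of Schur functors.

Let $\mathcal B$ be the category of the $T^m$, $m\leq d$. Its morphisms do not increase $m$, and its endomorphism algebras $\FF[{\rm S}_m]$ are semisimple. So its simple modules have finite projective resolutions. The resolution of the simple module of type $\lambda$ has the form $\Hom(C^\bullet,-)$, for a complex $S_\lambda=C^0\to C^1\to\dots\to C^t$ in which each $C^j$, $j>0$, is a sum of Schur functors of degree $<|\lambda|$.

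Let $Z^j\subset C^j$ be the cocycles. We show by descending induction that \eqref{eq:formula} holds for $Z^j$, and that $\Hom(Z^j,-)$ is the cokernel of $\Hom(C^{j+1},-)\to\Hom(C^j,-)$. This is clear for $j=t$. Assume it for $j+1$. Then $C^j\to Z^{j+1}$ induces an injection on both sides of \eqref{eq:formula}. In particular it is surjective after applying $\Phi$, and so it is eventually surjective by Theorem \ref{thm:detect}. The long exact cohomology sequences break into short ones, and give the claim for $j$.

Thus \eqref{eq:formula} holds for $Z^0=V_\lambda$, and $\Phi V_\lambda=S_\lambda$. If $P\subset V_\lambda$ is nonzero, then $\Phi P\to S_\lambda$ is nonzero by adjunction, hence surjective. So $V_\lambda/P$ is eventually zero, and $V_\lambda$ is simple. As $S_\lambda/V_\lambda\subset C^1$, induction on the degree shows that every tensor module is a finite extension of modules $V_\lambda$. This gives the vanishing in odd degrees, the exactness, and then \eqref{eq:formula}.

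The multiplicity of $V_\lambda$ in a Schur functor $S$ is that of $S_\lambda$ in $\Phi S$. It is given by the same rule of partial matchings as in Weyl's decomposition in characteristic zero. Hence $\dim V_\lambda(H_g)=d_\lambda$.

For (3), the growth condition says that $\Phi M$ is a polynomial functor of degree $\leq d$. Let $M'$ and $P$ be the kernel and the image of the unit $M\to\Phi M$. Then $P$ is a tensor module, and $\Phi M\to\Phi P$ is split injective. As $H_1(G(W),P_\infty)=0$, we get $\Phi M'=0$. By Theorems \ref{thm:PS} and \ref{thm:detect}, $M'$ is eventually zero.
\end{proof}

\section{The congruence subgroups of the braid groups}\label{sec:fg}

Let $\Gamma_g=\pi_1(\Ucal_g)$ be the braid group on $2g+1$ strands. It acts on the mod $p$ homology $H_g$ of the double cover of a disc branched at $2g+1$ points. The map $\Gamma_g\to G_g$ is surjective \cite{AC}, with kernel $K_g$.

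For $g<g'$, the space $H_g^\perp\cap H_{g'}$ has a basis given by a chain of curves that are lifts of curves disjoint from the smaller disc. The Dehn twists about the latter centralize $\Gamma_g$. They act as squares of transvections, and so generate $\Sp(H_g^\perp\cap H_{g'})$, because $p$ is odd. Therefore the groups $H_b(K_g,\ZZ)$ form a symplectic module $H_b(K,\ZZ)$, and likewise for other coefficients.

Consider a disc with $n$ marked points, possibly some further punctures, and a nonempty finite union $I$ of boundary intervals. A \emph{fork} is an embedded Y-shaped tree with two leaves at marked points and the third in $I$. Let $\mathcal Y_n$ be the complex whose simplices are isotopy classes of systems of disjoint forks. The link of a vertex is a complex of the form $\mathcal Y_{n-2}$. The following proof adapts one from \cite[Sec.~3]{BFMWZ}.

\begin{lm}\label{lm:forks}
We have $\tilde H_j(\mathcal Y_n,\ZZ)=0$ for $n\geq4j+6$.
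\end{lm}
\begin{proof}
We use induction on $j$, the case $j=-1$ being clear. Fix a fork $w_0$ with marked points $q,q'$. Given a $j$-cycle $z$ and a vertex $w$, write $z=w*c+z'$, where $z'$ does not involve $w$ and $c$ is a cycle in the link of $w$.

If $w$ uses $q$, fill $c$ in the link. This replaces $z$ by a homologous cycle without $w$, and introduces no vertex that uses $q$. Having removed all such vertices, regard $q$ as a puncture and remove the vertices that use $q'$ in the same way.

Now represent the vertices of $z$ by forks in general position, so that adjacent vertices are disjoint. Among their intersections with $w_0$, choose one with no other intersection beyond it, going from $I$ towards $q$ and $q'$. Say it lies on $w$, and let $\beta$ be the part of $w_0$ beyond it. Push $w$ across $\beta$ to obtain a fork $w'$.

The cycle $c$ lies in the complex of the disc cut along $w\cup\beta$, in which $q,q'$ are not used. This is a complex $\mathcal Y_{n-4}$, and it maps to the links of both $w$ and $w'$. By induction $c$ bounds there, so $z$ is homologous to $w'*c+z'$. This cycle has fewer intersections with $w_0$. Eventually $z$ lies in the star of $w_0$.
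\end{proof}

\begin{prop}\label{prop:fg}
The symplectic module $H_b(K,\ZZ)$ is finitely generated for every $b$.
\end{prop}
\begin{proof}
Take $n=2g+1$, no punctures, and a single interval $I$, which orders the vertices of each simplex. For $i<g$ the group $\Gamma_g$ acts transitively on the $i$-simplices, with stabilizer $\Gamma_{g-i-1}$.

The preimage in the double cover of a path from $I$ to a marked point is an arc. Closing it along a fixed half of the boundary gives a class in $H_g$. A fork gives two such paths, so an $i$-simplex gives a sequence $v=(v_0,\dots,v_{2i+1})$. With a suitable orientation, $\langle v_a,v_{a'}\rangle=1$ for $a<a'$. This Gram matrix is nondegenerate. So, by Witt's theorem, the $K_g$-orbits of $i$-simplices are exactly the sequences with this Gram matrix. They form a semi-simplicial set $\mathcal Z(H_g)$, whose face maps delete pairs.

For a symplectic module $M$ put
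\[C_i(M)(V)=\bigoplus_{v\in\mathcal Z_i(V)}M(v^\perp),\qquad C_{-1}(M)=M.\]
The augmented spectral sequence for the action of $K_g$ has $E^1_{i,j}=C_i(H_j(K,\ZZ))_g$. By Lemma \ref{lm:forks} it converges to zero in a range that grows with $g$.

We claim that $C_\bullet(M)_\infty$ is acyclic for all $M$. Resolving $M$ by sums of representable modules, it suffices to show that $\mathcal Z(H_\infty)$ is acyclic. List the simplices $\sigma$ of a finite subcomplex, faces first. Choose successively vertices $c_\sigma$ whose two vectors are linearly independent modulo all the vectors present so far, and which can be appended to every vertex of $\sigma$ and to every earlier $c_\tau$. This is possible since these conditions prescribe pairings with linearly independent vectors.

The subcomplex spanned by $\sigma$ and the $c_\tau$, $\tau\subseteq\sigma$, is a cone. It contains the simplex spanned by these $c_\tau$. By the acyclic carrier theorem, the inclusion of our subcomplex is chain homotopic to a map into the simplex spanned by all the $c_\sigma$. This proves the claim.

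Assume now that $H_j(K,\ZZ)$ is finitely generated for $j<b$. Then so is $C_i(H_j(K,\ZZ))$. By the claim and Theorem \ref{thm:PS}, each $E^2_{i,j}$ with $j<b$ is eventually zero. Hence so is $E^2_{-1,b}$. This says that $H_b(K_g,\ZZ)$ is generated by the image of $H_b(K_{g-1},\ZZ)$ for large $g$. Each $H_b(K_g,\ZZ)$ is a finitely generated group, so we are done.
\end{proof}

\section{Hyperelliptic curves with a marking}\label{sec:marked}

Let $\Delta=W\rtimes Z$, where $Z=\langle r_0\rangle$ has order two and acts by $-1$, and let $c=Wr_0$ be the set of reflections. Markings of $H_g$ correspond $\Gamma_g$-equivariantly to tuples in $c^{2g+1}$ with product $r_0$. The correspondence restricts a $\Delta$-valued monodromy to the double cover.

Let $z$ be the tuple obtained by concatenating the pairs $(r,r)$ for $r\in c$. The infinite tuple $r_0zz\cdots$ defines a generic marking $\mu$. Let $\Gamma(W)\subset\Gamma_\infty$ be its stabilizer, so that
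\begin{equation}\label{eq:ext}
1\to K_\infty\to\Gamma(W)\to G(W)\to1
\end{equation}
is exact. An element $\gamma\in\GL(W)$ permutes the pairs in $z$. Realize this permutation by a braid on each copy of $z$. Conjugation by these braids is an automorphism of \eqref{eq:ext}, and they change $\mu$ into $\gamma\mu$. This is the action of $\GL(W)$ used below.

\begin{prop}\label{prop:marked}
\begin{enumerate}
\item The map $\Gamma(W)\to\Gamma_\infty$ is an isomorphism on homology with coefficients in $\ZZ[1/p]$.
\item Let $p\geq8k+3$ and $L=W^\vee[0]\oplus W^\vee[1]$. In degrees $\leq k$, the $\GL(W)$-module $H^\bullet(\Gamma(W))$ has the same composition factors as
\[\Sym\big(S^2W^\vee[1]\oplus S^2W^\vee[2]\big)\otimes\mathcal S^\bullet(L).\]
\end{enumerate}
\end{prop}
\begin{proof}
Let ${\rm Hur}$ be the Hurwitz monoid, the disjoint union of the homotopy quotients of the sets $c^n$ by the braid groups. The element $z$ is central in its homology, and every component divides a power of $z$. By the group completion theorem \cite{MS}, $\Gamma(W)$ has the homology of $\Omega_0B{\rm Hur}$.

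The space $B{\rm Hur}$ is the rack space of $c$; see \cite{RWHur} and \cite[App.~A]{LL}. This is the cubical complex with one $n$-cube for each element of $c^n$. Its $\Delta$-cover is the topological monoid $\mathcal J$ obtained from $\Delta$ by freely adjoining a path from $1$ to $r_0$ that commutes with the centralizer $Z$ of $r_0$; compare \cite{Cla}. Indeed, the $n$-cubes of this monoid are indexed by $\Delta\times_Z\dots\times_Z\Delta=c^n\times\Delta$, and their faces are those of the rack space.

Since $Z$ acts freely on $\Delta$ on both sides, $\mathcal J$ is the homotopy pushout of the diagram of monoids $\Delta\leftarrow Z\times\mathbb N\to Z$. It is connected. Hence $\mathcal J\simeq\Omega A$, where $A$ is the homotopy pushout of
\[B\Delta\longleftarrow BZ\times S^1\longrightarrow BZ.\]
So $\Gamma(W)$ has the homology of $\Omega_0^2A$, naturally in $W$.

Let $A_0$ be the space obtained for $W=0$. Then $A=B\Delta\cup_{BZ}A_0$. The map $A\to A_0$ is therefore a $\ZZ[1/p]$-homology equivalence of simply connected spaces, which gives (1).

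After completion at $p$ we have $A\simeq A'\vee S^2$, where $A'$ is the completion of $B\Delta$. The ring $H^\bullet(A')$ is the even Veronese subring of $H^\bullet(W)=\Sym(W^\vee[1]\oplus W^\vee[2])$, so it is Koszul. In the Eilenberg--Moore spectral sequence for $H_\bullet(\Omega A')$, the scalars $\FF^\times$ thus act on $\Ext^j$ with weight $2j$. Since $2(k+3)<p-1$, there are no differentials in degrees $\leq k+2$.

The ring $H_\bullet(\Omega A)$ is the free product of $H_\bullet(\Omega A')$ and $H_\bullet(\Omega S^2)$. By Koszul duality and the Poincar\'e--Birkhoff--Witt theorem, $H^\bullet(\Omega A)$ has the composition factors of $\Sym(\Lie(L))$ in this range. Being a commutative Hopf algebra, it is free on its indecomposables $Q$ in degrees $<2p$. So $Q$ has the composition factors of $\Lie(L)$. The terms of bracket length one are
\[(\Lambda^2W^\vee\oplus\FF)[1]\oplus(W^\vee\otimes W^\vee)[2]\oplus S^2W^\vee[3].\]

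At $p$ we have $\pi_1\Omega A=H_2(A,\ZZ)=\ZZ\oplus\Lambda^2W$. The cohomology of this group is free on $(\Lambda^2W^\vee\oplus\FF)[1]\oplus\Lambda^2W^\vee[2]$. These classes are primitive and inject into $H^\bullet(\Omega A)$, hence into $Q$. So the universal cover of $\Omega A$ has cohomology free on the quotient $Q'$ of $Q$ by these classes. Its loop space $\Omega_0^2A$ has cohomology free on $Q'$ shifted down by one, by the Eilenberg--Moore spectral sequence, which in our range is generated by ${\rm Tor}_1$. This is (2).
\end{proof}

\section{The mod $p$ cohomology of $\Ucal_g[p]$}\label{sec:coh}

In this section $p\geq8k+3$. Write $\Kcal_b$ for the symplectic module $H_b(K,\FF)$. It is finitely generated by Proposition \ref{prop:fg} and Theorem \ref{thm:PS}. For each $W$ and $n$, the extension \eqref{eq:ext} gives a spectral sequence
\[E_2^{a,b}=H^a\big(G(W),(\Kcal_b\otimes T^n)^\vee_\infty\big)\Longrightarrow H^{a+b}\big(\Gamma(W),(T^n_\infty)^\vee\big).\]
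Each page is the inverse limit of the corresponding finite-dimensional pages in finite genus. So we may compute products and differentials in finite genus.

\begin{lm}
For $b\leq k$, the module $\Kcal_b$ is a tensor module of degree $\leq4b$.
\end{lm}
\begin{proof}
Take $n=0$. The dimension of $\Phi\Kcal_b(W)$ is at most that of $H^b(\Gamma(W))$ plus those of finitely many terms $E_2^{a,b'}$ with $b'<b$. By Proposition \ref{prop:marked}(2), induction and \eqref{eq:formula}, this is $O((\dim W)^{4b})$. Apply Proposition \ref{prop:tensor}(3).
\end{proof}

A map $u:\Kcal_b\to T^m$ gives invariant classes $u_g\in H^b(K_g,H_g^{\otimes m})$, and we call $u$ a \emph{natural class}. Let $\Ecal^b(m)$ be the space of natural classes such that $u_g$ extends to $\Gamma_g$ for every $g$. These spaces are stable under permutations and contractions. Let $R_b$ be the quotient of $\Kcal_b$ by the common kernel of all these classes. By exactness of $\Hom(-,T^m)$,
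\[\Hom(R_b,T^m)=\Ecal^b(m).\]
We define $R^b\subset H^b(K_g)$ to be the dual of $R_b$.

If $\rho$ is the integral symplectic representation, then $\gamma\mapsto(\rho(\gamma)-1)/p$ modulo $p$ is a natural class $X\in H^1(K_g,\spg_{2g})$. Its transgression is the class of $\Sp_{2g}(\ZZ/p^2\ZZ)$, so $d_2X=e$ after fixing a sign. It defines the map $\Lambda^\bullet(\spg_{2g}^\vee)\to H^\bullet(K_g)$. Put
\[\mathcal D=H^\bullet\big(G(W),(\Lambda^\bullet\spg\otimes R_{\leq k}\otimes T^n)_\infty^\vee\big),\qquad \kappa_i=\operatorname{tr}(Xe^{2i-1}).\]
The class $\kappa_i$ has bidegree $(4i-2,1)$. Multiplication gives a map $\mathcal D\to E_2$.

\begin{lm}\label{lm:strings}
In total degrees $\leq k+2$ the space $\mathcal D$ has a differential compatible with $d_2$. Its cohomology is $\Lambda(\kappa_1,\kappa_2,\dots)\otimes N$, where $N$ lies in the column $a=0$ and maps to permanent cycles. Moreover:
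\begin{enumerate}
\item if $W=0$, then $N=H^0(G_\infty,(R_{\leq k}\otimes T^n)_\infty^\vee)$;
\item if $n=0$, then $N=\Sym(S^2W^\vee[1]\oplus S^2W^\vee[2])\otimes\bigoplus_m\Ecal^{\leq k}(m)\otimes_{{\rm S}_m}L^{\otimes m}$.
\end{enumerate}
\end{lm}
\begin{proof}
Apply \eqref{eq:formula} to $R_b$, regarding $\Lambda^i\spg$ as a summand of $T^{2i}$. We find that $\mathcal D$ is the sum over $m$ of $\Ecal^{\leq k}(m)$ tensored over ${\rm S}_m$ with a space of configurations of \emph{strings}.

A string is a word in the matrices $X$ and $e$. It is either closed, and then stands for a trace, or has two ends. An end is one of the $m$ legs, one of the $n$ outputs, or a label in $W^\vee$. The restrictions are these:
\begin{itemize}
\item a word joining two legs or two labels is nonempty;
\item the letter next to a label is not $e$;
\item a closed word contains an $X$.
\end{itemize}
Words are identified under reversal, and closed words also under rotation, with the signs given by the degrees and by the fact that $X$ and $e$ are skew-adjoint. We only need configurations with at most $k+3<p$ letters.

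The differential replaces a letter $X$ by $e$ in all possible ways, and discards forbidden words. To see that it is compatible with $d_2$, use the Leibniz rule and three facts. The classes in $\Ecal$ are permanent cycles. We have $\mu\circ e=0$, because $e$ is natural and $G(W)$ acts trivially on $W$. Finally $\operatorname{tr}(e^j)=0$, because $H^{2j}(G(W))=0$.

The differential preserves the shape of a configuration, including the length of each word. The symmetry group of a shape has order prime to $p$. So we can compute the cohomology one string at a time. Let $C$ be the acyclic complex $\FF X\to\FF e$.

An open string of length $l$ contributes $C^{\otimes l}$, except that a factor next to a label is replaced by $\FF X$. This is acyclic unless $l=0$, or $l=1$ and some end is a label, or $l=2$ and both ends are labels. The surviving strings with two labels are $wXw'$ and $wXXw'$, and both are symmetric in $w,w'$. The surviving strings from a leg to a label span $L$.

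A closed string of length $l$ contributes $C^{\otimes l}/\FF e^{\otimes l}$. Its cohomology is spanned by $\operatorname{tr}(Xe^{l-1})$. The dihedral group acts on it as on $\operatorname{tr}(e^l)$, so rotations act trivially and reflections by $(-1)^l$. It survives exactly for even $l$.

This gives the stated cohomology. The class $wX$ has bidegree $(0,1)$ and is killed by $d_2$, so it is a permanent cycle. The elements of $N$ are obtained by products and contractions from such classes, labels, and classes in $\Ecal$. So they are permanent cycles too.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main:coh}]
We use induction on $k$, and include in the statement that $\theta_i$ is a natural class with $d_r\theta_i=0$ for $r<4i-2$ and $d_{4i-2}\theta_i=\kappa_i$. In degree zero there is nothing to prove. Assume the result in degrees $<k$.

\emph{Step 1: a model spectral sequence.} Let $E_2'=\mathcal D\otimes\FF[\theta_i]$, using the $\theta_i$ constructed so far. Give it the differential of Lemma \ref{lm:strings}, together with $d_{4i-2}\theta_i=\kappa_i$ on the appropriate page. The $\kappa_i$ are permanent cycles in $E$, as they are $d_2$-cycles in the row $b=1$. By the Leibniz rule, multiplication is a morphism of spectral sequences $f:E'\to E$ in total degrees $\leq k+2$. By hypothesis $f$ is bijective on the rows $b<k$ of the second page. Induction on $r$ now gives:
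\begin{itemize}
\item[(a)] $f:E_r'^{\,a,b}\to E_r^{a,b}$ is surjective if $b<k$ and $a+b\leq k+1$;
\item[(b)] it is injective if $b<k-r+2$ and $a+b\leq k+2$.
\end{itemize}

Suppose that $k=4i-2$, and take $W=0$, $n=0$. The class $\kappa_i$ is nonzero in $E'_k$, hence in $E_k$ by (b). But $H^{k+1}(\Gamma_\infty)=0$, since $2\leq k+1<2p-2$ \cite[Ch.~III]{CLM}. So $\kappa_i=d_k\theta_i$ for some $\theta_i\in E_k^{0,k}\subset\Hom(\Kcal_k,T^0)$. The same relation then holds for all $W$, by restriction. We adjoin $\theta_i$ to the model, which does not affect (a) and (b). In every case we now have $E'_\infty=N$ in total degrees $\leq k+1$.

\emph{Step 2: comparison.} By (a), $E_\infty^{a,k-a}=0$ for $a>0$. We claim that $f$ induces an isomorphism
\begin{equation}\label{eq:comparison}
E_2'^{\,0,k}/N^k\xrightarrow{\ \sim\ }E_2^{0,k}/E_\infty^{0,k}.
\end{equation}
By (a) and (b), $f$ is bijective on the target of every differential leaving the position $(0,k)$. This gives injectivity.

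For surjectivity, let $y\in E_r^{0,k}$ and write $d_ry=f(y')$. By (b), $y'$ is a permanent cycle. It lies in the column $a=r$, where $E_\infty'$ vanishes, so $y'=d_rx$ for some $x\in E_r'^{\,0,k}$. Then $y-f(x)$ survives to the next page. Repeating this proves the claim.

\emph{Step 3: the product decomposition.} Take $W=0$. Let $I_k$ be the tensor module dual to the sum of those terms of degree $k$ in $\Lambda^\bullet(\spg^\vee)\otimes\FF[\theta_i]\otimes R^\bullet$ other than $R^k$. By \eqref{eq:comparison} and Lemma \ref{lm:strings}(1), for every $n$,
\begin{equation}\label{eq:split}
E_2^{0,k}=E_\infty^{0,k}\oplus H^0\big(G_\infty,(I_k\otimes T^n)_\infty^\vee\big).
\end{equation}
By \eqref{eq:formula}, an element of $E_2^{0,k}$ is uniquely a sum of natural classes multiplied by bare edges between outputs.

For two outputs $i,j$, define an operator $\nu_{ij}$ as follows. Restrict a class from $K_{g+1}$ to $K_g$, and insert a symplectic basis of $H_g^\perp\cap H_{g+1}$ in the slots $i,j$. This operator deletes a bare edge $ij$ and kills the terms that do not have one. So the natural classes are the common kernel of the $\nu_{ij}$. These operators preserve both summands of \eqref{eq:split}. Therefore
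\[\Hom(\Kcal_k,T^n)=\Ecal^k(n)\oplus\Hom(I_k,T^n)\]
for all $n$. The map of tensor modules $\Kcal_k\to R_k\oplus I_k$ thus becomes an isomorphism after applying $\Phi$. By Proposition \ref{prop:tensor} it is eventually an isomorphism.

\emph{Step 4: the composition factors.} Take $n=0$. Now $f$ is bijective on $E_2^{0,k}$, so Step 2 gives $H^k(\Gamma(W))\simeq N^k$. This is $\GL(W)$-equivariant for the action on labels, since the automorphisms of Section \ref{sec:marked} fix all natural classes.

Compare Lemma \ref{lm:strings}(2) with Proposition \ref{prop:marked}(2), and cancel the first factors. We see that $\bigoplus_m\Ecal^\bullet(m)\otimes_{{\rm S}_m}L^{\otimes m}$ and $\mathcal S^\bullet(L)$ have the same composition factors in degrees $\leq k$. The contributions of $\Ecal^b$ and $\mathcal S^b$ agree for $b<k$, by induction. What remains in degree $k$ is $\Phi R_k(W)^\vee$ on one side and $\mathcal S^k(W^\vee)$ on the other. These have degree $\leq4k<p-1$, so they contain the same Schur functors. By Proposition \ref{prop:tensor}(2), $V_\lambda$ occurs $m_{k,\lambda}$ times in $R_k$.
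\end{proof}

\section{The Brauer group of $\Ucal_g[p]$}\label{sec:Br}

We first show that the mod $p$ cohomology determines the $p$-local homology up to a part that does not depend on $g$.

\begin{lm}\label{lm:exponent}
Let $p\geq8k+3$ and $M=H_k(K,\ZZ_{(p)})$. For large $g$, the group $G_g$ acts trivially on $pM_g$, and $pM_g\simeq p\cdot(M_\infty)_{G_\infty}$.
\end{lm}
\begin{proof}
The module $M/pM\subset\Kcal_k$ is a tensor module of degree $\leq4k$. So a transvection $t$ satisfies $(t-1)^{4k+1}=0$ on $M/pM$, and hence $(t-1)^p=0$ on $M/p^2M$. Expanding $t^p=1$ gives $p(t-1)=0$ on $M/p^2M$.

Thus $G_g$ acts trivially on $p^jM_g/p^{j+1}M_g$ for all $j\geq1$. As it is perfect, it acts trivially on $pM_g$. By Theorem \ref{thm:PS}, $pM_g=pM_\infty$ for large $g$. Finally $H_1(G_\infty,M_\infty/p)=0$ by Proposition \ref{prop:tensor}(1), so $pM_\infty$ injects into the coinvariants of $M_\infty$.
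\end{proof}

Recall from \cite[Ch.~III]{CLM} that the first three integral homology groups of $\Gamma_\infty$ are $\ZZ$, $\ZZ/2\ZZ$ and $\ZZ/2\ZZ$. The last two are generated by the tori of the commuting standard generators $(\sigma_1,\sigma_3)$ and $(\sigma_1,\sigma_3,\sigma_5)$.

\begin{prop}\label{prop:ppart}
Let $p\geq19$. For large $g$ we have
\[H_1(K_g,\ZZ_{(p)})\simeq\ZZ_{(p)}\oplus\FF^{\,s+\rho_1-1},\qquad H_2(K_g,\ZZ_{(p)})\simeq\FF^{\,r_g}.\]
\end{prop}
\begin{proof}
We use the homology spectral sequence of \eqref{eq:ext} for $W=0$, and the fact that $G_\infty$ is $\ZZ_{(p)}$-acyclic. The coinvariants of $M=H_1(K_\infty,\ZZ_{(p)})$ are $\ZZ_{(p)}$. So $pM\simeq\ZZ_{(p)}$ by Lemma \ref{lm:exponent}.

The coinvariants of $H_2(K_\infty,\ZZ_{(p)})$ are a quotient of $H_2(G_\infty,M)$. This group injects into $H_2(G_\infty,M/pM)$, so it is killed by $p$. By Lemma \ref{lm:exponent}, so is $H_2(K_g,\ZZ_{(p)})$.

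By Main Theorem \ref{main:coh},
\[\dim H^1(K_g)=s+\rho_1,\qquad\dim H^2(K_g)=\binom s2+s\rho_1+\rho_2+1.\]
The universal coefficient theorem now gives both ranks.
\end{proof}

The values of $\rho_1,\rho_2$ in the Introduction follow from $\mathcal S^1=\Lie_2$ and $\mathcal S^2=\Lambda^2\Lie_2\oplus\Lie_3$, where
\[\Lie_2=S_{22}\oplus S_{11}\oplus S_\emptyset,\qquad\Lie_3=S_{321}\oplus S_{22}\oplus S_{211}\oplus S_{11}.\]

\begin{prop}\label{prop:away}
For large $g$ we have $H_2(K_g,\ZZ[1/p])\simeq\ZZ/(p^2-1)\ZZ\oplus\ZZ/2\ZZ$.
\end{prop}
\begin{proof}
All coefficients in this proof are $\ZZ[1/p]$. Compare \eqref{eq:ext} with the extension for $W=0$. The middle and right-hand groups have the same homology, by Proposition \ref{prop:marked}(1) and Lemma \ref{lm:Witt}(3). So for $M=H_1(K)$ the map $\Phi M(W)\to\Phi M(0)$ is an isomorphism.

The map from $M$ to the constant module $\Phi M(0)$ is eventually surjective. Since $G(W)$ is perfect, its kernel is killed by $\Phi$. By Theorem \ref{thm:detect}, $M$ is eventually constant. The two spectral sequences now agree in the rows $0$ and $1$, and the same argument shows that $H_2(K)$ is eventually constant.

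By \eqref{eq:Sp}, for large $g$ we obtain an exact sequence
\[H_3(\Gamma_\infty)\to\ZZ/(p^2-1)\ZZ\to H_2(K_g)\to H_2(\Gamma_\infty)\to0.\]
The first map is zero, as $\sigma_1,\sigma_3,\sigma_5$ generate a $p$-group in $G_\infty$. The torus of $(\sigma_1^p,\sigma_3^p)$ lifts the generator of $H_2(\Gamma_\infty)$. A braid exchanging $\sigma_1$ and $\sigma_3$ changes the sign of this lift, and it acts trivially. So the lift has order two, and the extension splits.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main:Br}]
Propositions \ref{prop:ppart} and \ref{prop:away} give $H_2(K_g,\ZZ)$. The variety $\Ucal_g[p]$ is smooth and affine, so its Brauer group is its cohomological Brauer group \cite{Gab}. By the Kummer sequence, this is the quotient of
\[H^2(\Ucal_g[p],\bQ/\ZZ)=\Hom(H_2(K_g,\ZZ),\bQ/\ZZ)\]
by a divisible subgroup. The group is finite, so that subgroup is zero.
\end{proof}

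The class of order two in \cite{DP} is that of a Schur double cover of the symmetric group. In that cover the lifts of two disjoint transpositions anticommute. So the class is nonzero on the torus of $(\sigma_1^p,\sigma_3^p)$, and it generates the first summand of Main Theorem \ref{main:Br}.

We end by forgetting the choice of equation. Let $\Hcal_g^w[p]$ be the moduli space of hyperelliptic curves with a Weierstrass point and a level $p$ structure.

\begin{cor}
Let $p\geq19$, and let $g$ be large with $p\nmid g(2g+1)$. The $p$-primary part of $\Br(\Hcal_g^w[p])$ is elementary abelian of rank $r_g-s-\rho_1+1$.
\end{cor}
\begin{proof}
The space $\Hcal_g^w[p]$ classifies the quotient $\bar K_g$ of $K_g$ by the square of the full twist. This central element has length $4g(2g+1)$, which is a unit at $p$. By the Leray--Hirsch theorem applied to the length homomorphism,
\[H_\bullet(K_g,\ZZ_{(p)})\simeq H_\bullet(\bar K_g\times\ZZ,\ZZ_{(p)}).\]
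Now apply Proposition \ref{prop:ppart} and the Kummer sequence.
\end{proof}

\end{document}
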